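\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\dimA}{\dim_{\mathcal A}}
\newcommand{\R}{\mathsf R}
\newcommand{\Z}{\mathsf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}

\begin{document}

\title[Quasicircles and Trees in Optimal Dimension]{Quasicircles and Quasiconformal Trees in Euclidean Spaces of Optimal Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a quasiconformal tree has a bi-Lipschitz embedding into $\R^n$, $n\ge2$, if and only if its Assouad dimension is less than $n$. The same criterion holds for arbitrary subsets of bounded turning trees, and for bounded turning continua with finitely many loops (assumed topologically planar when $n=2$). This extends a theorem of Herron and Meyer on quasicircles and answers a question of Kinneberg. We deduce that every quasiconformal tree is quasisymmetric to a quasiconvex planar tree, which answers a question of Bonk and Meyer.
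\end{abstract}

\maketitle

\section{Introduction}

A \emph{quasiconformal tree} is a metric tree that is doubling and of bounded turning. (Terminology is explained in Section~\ref{S:prelim}.) Among Jordan curves, the same two conditions single out the metric quasicircles \cite{TV}. We determine which Euclidean spaces contain a bi-Lipschitz copy of such a space.

Our starting point is the work of Herron and Meyer \cite{HM}. Following Rohde \cite{Ro}, they built a catalog of snowflake type models for metric quasicircles, and in part (C) of their main theorem they drew this conclusion.
\begin{quote}\em
The metric quasicircles that have a bi-Lipschitz copy in the plane are exactly those of Assouad dimension less than two.
\end{quote}
David and Vellis \cite[Proposition~8.1]{DV} found the sharp target dimension for all quasiarcs. For ultrametric spaces of Assouad dimension less than $n$, embeddings into $\R^n$ go back to Luukkainen and Movahedi-Lankarani \cite{LM}.

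Less has been known in the presence of branching. Gupta, Krauthgamer and Lee \cite{GKL} embedded doubling geodesic trees into Euclidean spaces, and David, Eriksson-Bique and Vellis \cite{DEV} proved the following.
\begin{quote}\em
Every quasiconformal tree has a bi-Lipschitz copy in some $\R^N$, with $N$ depending on its doubling and bounded turning constants.
\end{quote}
These results do not identify the least $N$. Kinneberg \cite[Question~1]{Ki} asked whether a quasiconformal tree of Assouad dimension less than two has a bi-Lipschitz copy in the plane. Bonk and Meyer \cite[Section~10]{BM} asked whether every quasiconformal tree has at least a quasisymmetric copy in the plane, and whether that copy can be quasiconvex. Chrontsios-Garitsis, Ioannidis and Vellis \cite[Corollary~1.5]{CIV} settled the latter question for trees with uniformly separated branch points. Both questions are listed as open in \cite{CIV}, and the second again in \cite{IV}.

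We answer both. Call a metric space \emph{tree-like} if there is a constant $C$ such that each of its finite subsets is isometric to a subset of a $C$-bounded turning tree. Examples are ultrametric spaces, subsets of $\R$-trees, and subsets of bounded turning trees. The ambient trees need not be doubling.

\begin{thm*}
Let $n\ge2$.
\begin{itemize}
\item[(A)] Let $X$ be a bounded turning continuum that contains at most finitely many Jordan curves. If $n=2$, assume that $X$ is homeomorphic to a planar set, as every tree and every Jordan curve is. Then $X$ has a bi-Lipschitz embedding into $\R^n$ if and only if $\dimA(X)<n$.
\item[(B)] A tree-like space $X$ has a bi-Lipschitz embedding into $\R^n$ if and only if $\dimA(X)<n$.
\item[(C)] For each $\alpha>1$, every quasiconformal tree is quasisymmetrically equivalent to a quasiconvex tree in $\R^2$ of Assouad dimension at most $\alpha$.
\end{itemize}
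\end{thm*}

The statement of Herron and Meyer is the case of (A) in which $X$ is a Jordan curve and $n=2$. For trees, Jordan curves and tree-like spaces the embeddings are quantitative: if $X$ is $(H,s)$-homogeneous with $s<n$, the bi-Lipschitz constant depends only on $n,s,H$ and the bounded turning constant. Our planar embeddings of trees can also preserve the cyclic order of branches. Together with an extension theorem of Ioannidis and Vellis, this gives a version of (C) for quasiconformal maps of the whole plane; see Corollary~\ref{C:global}.

The proof runs as follows. We cut a tree at well separated double points, in the spirit of \cite{BM}. Since $s<n$, the pieces fit into disjoint cubes of their own size, just as the balls of an ultrametric space do. The new step is the way they are reconnected. At each cut we set aside a tiny part of the tree and stretch it into a thin wire, so that joining the cubes becomes a topological problem. The stretching is large, and it must not compound. So a highly stretched arc is subdivided with no further stretching, and it may be rearranged only after its own crookedness has used up the stretch. This last alternative is modeled on the two-choice rule of \cite{HM}.

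Section~\ref{S:prelim} collects background and shows how to divide a tree. Section~\ref{S:tiles} contains the construction of the embedding. The Theorem is proved in Section~\ref{S:proof}.

\section{Preliminaries}\label{S:prelim}

We fix notation, recall some standard facts, and then prove the division result, Proposition~\ref{P:cut}.

\subsection{Notation and Terminology}\label{s:basic}
Metrics are denoted by $d$, and $B(x,r)$ is a closed ball. A \emph{continuum} is a compact connected metric space with more than one point. It is \emph{$C$-bounded turning} if any two points $x,y$ lie in a compact connected set of diameter at most $C\,d(x,y)$. It is \emph{quasiconvex} if, for some $C$, they can always be joined by a path of length at most $C\,d(x,y)$. An embedding $f$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $d(x,y)\le t\,d(x,z)$ implies $d(f(x),f(y))\le\eta(t)\,d(f(x),f(z))$.

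A \emph{tree} is a locally connected continuum that contains no Jordan curve. Its points $x,y$ are joined by a unique arc $[x,y]$. The \emph{hull} of a finite set is the union of the arcs between its points. A point is a \emph{leaf}, a \emph{double point} or a \emph{branch point} according as its complement has one, two, or more components. A tree is \emph{finite} if it has finitely many leaves; then all but finitely many of its points are double points. \emph{Cutting} a tree at finitely many double points means passing to the closures of the complementary components.

A \emph{tripod} is a union of three arcs that are disjoint except for a common endpoint. Two embeddings of a tree into $\R^2$ are \emph{like-oriented} if they give the legs of every tripod the same cyclic order. For an embedding $h$, this order is the sign of the winding number of $h(x)-h(y)$ as two distinct points $x,y$ of the tripod exchange places twice by way of the third leg. Hence it is preserved when embeddings converge uniformly to an embedding.

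We use the following form of the Arzel\`a--Ascoli theorem. Let $E_1\subset E_2\subset\cdots$ be compact sets with dense union in $X$, and let $f_j\colon E_j\to\R^n$ be $\Lambda$-bi-Lipschitz maps that are bounded at some point. Then a subsequence converges, uniformly on each $E_i$, to the restriction of a $\Lambda$-bi-Lipschitz embedding of $X$.

\subsection{Homogeneity and Porosity}
A set is \emph{$t$-separated} if distinct points in it have distance at least $t$. A space $X$ is \emph{$(H,s)$-homogeneous} if, whenever $0<t\le R$, each $t$-separated subset of diameter at most $R$ has at most $H(R/t)^s$ points. The \emph{Assouad dimension} $\dimA(X)$ is the infimum of the $s$ for which this holds with some $H$. It is a bi-Lipschitz invariant. The space is \emph{doubling} if $\dimA(X)<\infty$, and this is a quasisymmetric invariant.

A set $E\subset\R^n$ has $\dimA(E)<n$ if and only if it is \emph{porous}, meaning that for some $\eps>0$ every ball of radius $R$ contains a ball of radius $\eps R$ that misses $E$; see \cite[Theorem~5.2]{Lu}.

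\subsection{Reduction to 1-Bounded Turning}
On a $C$-bounded turning tree, the \emph{diameter distance} $(x,y)\mapsto\diam[x,y]$ is a $1$-bounded turning metric that is $C$-bi-Lipschitz equivalent to $d$. The same holds on a Jordan curve if one uses the smaller arc. See \cite[\S2.4]{HM} and \cite[Lemma~2.5]{BM}. In a $1$-bounded turning tree,
\begin{equation}\label{E:mono}
 z,w\in[x,y]\quad\Longrightarrow\quad d(z,w)\le d(x,y).
\end{equation}
Thus balls are connected, and $d(v,\cdot)$ is non-decreasing along arcs that start at $v$. We use these facts without further comment.

\subsection{Division of Trees}\label{s:division}
In this subsection $X$ is a finite, $1$-bounded turning, $(H,s)$-homogeneous tree. Put
\[
 K:=\lceil 6^sH\rceil,\qquad c_0:=\frac1{18(K+1)},\qquad M:=\lceil Hc_0^{-s}\rceil .
\]

\begin{lma}\label{L:split}
If $d(a,b)>kt$, with $k$ a positive integer and $t>0$, then there are points $a=z_0,z_1,\dots,z_k=b$, in order on $[a,b]$, such that $z_1,\dots,z_{k-1}$ are double points and $d(z_j,z_{j+1})>t$ for all $j$.
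\end{lma}
\begin{proof}
For $0<j<k$ choose $z_j\in[a,b]$ with $d(a,z_j)=j\,d(a,b)/k$. The triangle inequality gives $d(z_j,z_{j+1})>t$. This persists when the $z_j$ are moved to nearby double points.
\end{proof}

Given $v\in X$ and $t>0$, write $u:=d(v,\cdot)$. A \emph{ray} is an arc $[v,x]$ with $u(x)\ge3t$. A \emph{fork} is a point of $B(v,2t)$ that is the last common point of two rays.

\begin{lma}\label{L:rays}
There is a family of at most $K$ rays such that every ray coincides in $B(v,2t)$ with one of them. There is an open interval $I\subset(t,2t)$ of length $t/(K+1)$ that contains no value of $u$ at a fork, and $I$ can be chosen to omit one further prescribed number.
\end{lma}
\begin{proof}
Consider a family of rays, any two of which have their last common point in $B(v,2t)$. On each, pick a point with $u=3t$. These points are $t$-separated by \eqref{E:mono} and form a set of diameter at most $6t$, so the family has at most $K$ members. Take a maximal such family. Every ray then follows one of its members beyond $B(v,2t)$. Hence there are at most $K-1$ forks. Removing at most $K$ numbers from $(t,2t)$ leaves an interval of the required length.
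\end{proof}

For distinct double points $p,q$, the \emph{link} with \emph{ends} $p,q$ is the part containing $[p,q]$ that results from cutting $X$ at $p$ and $q$. It consists of $[p,q]$ and all branches attached to this arc between $p$ and $q$.

\begin{lma}\label{L:link}
If $d(x,y)\ge\eps>0$, then there is a link of diameter at most $\eps$ whose ends lie on $[x,y]$ and have distance greater than $c_0\eps$.
\end{lma}
\begin{proof}
Apply Lemma~\ref{L:rays} with $v=x$ and $t=\eps/6$, so that $[x,y]$ is a ray and $I$ has length $3c_0\eps$. Choose double points $p,q\in[x,y]$ whose $u$-values lie in $I$ and differ by more than $c_0\eps$. There is no fork on $[p,q]$, so $u<3t$ on the link with these ends.
\end{proof}

\begin{prop}\label{P:cut}
Suppose $\diam X\le1$, $0<\rho\le1$ and $0<\eps<c_0\rho$. Let $P$ be a non-empty $\rho$-separated set of leaves. Then $X$ can be cut at double points into pairwise disjoint links that miss $P$, and pairwise disjoint trees called \emph{blocks}, such that:
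\begin{enumerate}
\item[(a)] Each link has diameter at most $\eps$, and its ends have distance greater than $c_0\eps$.
\item[(b)] Each block has diameter at most $\rho$. The link ends and the points of $P$ in a block form a $c_0\rho$-separated set, so there are at most $M$ of them.
\item[(c)] There are at most $M\rho^{-s}$ blocks.
\end{enumerate}
\end{prop}
\begin{proof}
Root $X$ at a point $o\in P$ and put $t:=\rho/6$. We describe a step that starts from a point $v$, initially $v=o$. Let $Z$ be the tree formed by $v$ and all points beyond $v$. We assume, as is true for $o$, that the points of $P\cap Z$ other than $v$ have distance at least $c_0\rho$ from $v$.

At most one point of $P$ lies in $B(v,2t)$. So Lemma~\ref{L:rays}, applied in $Z$, gives an interval $I$ of length $3c_0\rho$ that contains no value of $u$ at a fork or at a point of $P$. Let $J$ be its closed middle third. Call the sets $\gamma\cap u^{-1}(I)$, with $\gamma$ a ray, \emph{strands}. Two strands are equal or disjoint, and in the second case the rays part at a point with $u\le\inf I$.

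On each strand Lemma~\ref{L:link} provides a link that satisfies (a) and has both ends in $u^{-1}(J)$. Links on different strands are disjoint. Since $\eps<c_0\rho$, they lie in $u^{-1}(I)$ and so miss $P$. Cut $Z$ at the near ends of these links, and let the part containing $v$ be a block. Every ray passes through a link, so $u<3t$ on this block and its diameter is at most $\rho$.

Each end of a new link has distance at least $t$ from $v$. It has distance at least $c_0\rho$ from $P$, as one sees by comparing values of $u$. The arc between the near ends of two new links contains a point with $u\le\inf I$, so these ends have distance at least $c_0\rho$. This proves (b) for the block, and it shows that the step can be repeated from the far end of each new link.

The arc between any two starting points contains two of the points listed in (b) that belong to one block. Hence the starting points are $c_0\rho$-separated. So the process stops, and (c) holds.
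\end{proof}

It is essential that the bounds in (b) and (c) do not depend on $\eps$.

\section{Triadic Cubes and Tiles}\label{S:tiles}

A tile is a tree placed in a cube in a controlled way. After a lemma on chains of cubes in \S\ref{s:cubes}, we show in \S\ref{s:tiles} that every tile can be subdivided into smaller tiles. Iteration gives a bi-Lipschitz embedding in \S\ref{s:embed}.

\subsection{Triadic Cubes}\label{s:cubes}
A \emph{triadic number} is an integer power of $3$. A \emph{triadic cube} of side $r$ is a set $Q=r(z+[0,1]^n)$ with $r$ triadic and $z\in\Z^n$. Its \emph{facets} are its $(n-1)$-dimensional faces. Divide each facet into $(n-1)$-cubes of side $3^{-\mu}r$. Their centers are the \emph{$\mu$-gates} of $Q$. Since $3$ is odd, each $\mu$-gate is also a $(\mu+1)$-gate. In particular, the center of a facet is a $\mu$-gate for every $\mu\ge0$.

A \emph{wiring problem} consists of an open set $V\subset\R^n$, finitely many triadic cubes with disjoint interiors, and finitely many pairs of \emph{terminals}. The terminals are distinct points of $V$, and each is a gate of one of the cubes and lies in no other. Let $U$ be the complement of the cubes in $V$. The problem is \emph{solvable} if the pairs can be joined by disjoint arcs that lie in $U$ except for their endpoints.

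\begin{lma}\label{L:chain}
Given a solvable wiring problem, the following holds for all sufficiently small triadic $\delta$. Each pair of terminals is joined by a \emph{chain} $R_1,\dots,R_k\subset V$ of distinct triadic cubes of side $\delta$ with interiors in $U$: consecutive cubes share a facet, and the terminals are centers of facets of $R_1$ and $R_k$ respectively. No cube belongs to two chains.
\end{lma}
\begin{proof}
A small open ball about a terminal meets $U$ in a half-ball. Enlarge the open arcs to disjoint domains in $U$, each containing such half-balls at its two terminals. In each domain join the terminals by a polygonal path that starts and ends perpendicularly to the facets. For small $\delta$, the terminals are centers of facets of triadic cubes of side $\delta$. The cubes of side $\delta$ that meet the open path then lie in $V$, have interiors in the domain, and form a family that is connected through facets. Take a shortest chain in this family between the two cubes at the terminals.
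\end{proof}

Each cube of a chain has an entry facet and a different exit facet. They may be opposite or adjacent.

\subsection{Tiles and Their Subdivision}\label{s:tiles}
Fix $n\ge2$, $0<s<n$ and $H\ge1$, and let $c_0,M$ be as in \S\ref{s:division}. Also fix $c\in(0,c_0/2]$ and an integer $\mu$ with $3^\mu\ge M$. From these \emph{data} we define four constants, in the following order.

Let $\lam_1$ be a triadic number so small that every triadic $\lam\le\lam_1$ satisfies, with $m=1/\lam$,
\begin{equation}\label{E:lambda}
 \lam<c,\qquad m\ge3^{\mu+5},\qquad Mm^s\le(m/9)^n .
\end{equation}
This is the only use of $s<n$. Let $\lam_2<c_0\lam_1/2$ be triadic.

There are finitely many wiring problems in which $V=(0,1)^n$, the cubes lie in $[0,1]^n$ and have side $\lam_1$ or $\lam_2$, and the terminals are $\mu$-gates. Choose a triadic $\delta<\min\{c_0,3^{-\mu}\}\lam_2$ for which Lemma~\ref{L:chain} applies to all the solvable ones. Finally put
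\[
 L:=\max\{1/c,\ \delta^{-n}/c_0\}.
\]

Consider triples $(X,Q,h)$, where $X$ is a finite, $1$-bounded turning, $(H,s)$-homogeneous tree, $Q$ is a triadic cube of side $r\ge\diam X$, and $h\colon X\to Q$ is a topological embedding. We require that $P:=h^{-1}(\partial Q)$ be a non-empty set of leaves, called \emph{ports}, and that $h(P)$ consist of $\mu$-gates of $Q$. Such a triple is a \emph{tile} if it is of one of two kinds.
\begin{itemize}
\item \emph{Plain:} $P$ is $cr$-separated.
\item \emph{Axial:} there are distinguished ports $a,b$ with $d(a,b)>r/L$, and every other pair of ports has distance at least $cr$. The points $h(a),h(b)$ are the centers of two facets that contain no other points of $h(P)$. If these facets are adjacent, then $P=\{a,b\}$.
\end{itemize}
In both cases $P$ is $(r/L)$-separated.

\begin{prop}\label{P:subdiv}
Every tile $(X,Q,h)$ of side $r$ has a finite family of tiles $(X_i,Q_i,h_i)$, its \emph{children}, with these properties.
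\begin{enumerate}
\item[(a)] The $X_i$ result from cutting $X$ at double points. The ports of $X_i$ are the cut points and the points of $P$ that it contains.
\item[(b)] The $Q_i$ lie in $Q$, have disjoint interiors, and have sides in $[\delta r,r/3]$.
\item[(c)] The $h_i$ together define an embedding $h'$ of $X$, with $h'=h$ on $P$ and $(h')^{-1}(\partial Q)=P$. It maps all ports of children into $(\delta r/2)\Z^n$. If $n=2$, then $h'$ and $h$ are like-oriented.
\item[(d)] If $Q_i$ meets $\partial Q$, then $Q_i\cap\partial Q$ lies in the relative interior of a facet of $Q$ that meets $h(P)$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $Q=[0,1]^n$.

\smallskip
\emph{Step 1: Cutting the tree.} Call the tile \emph{taut} if it is axial and $d(a,b)\le c_0\lam_1/2$.

If the tile is not taut, put $\lam:=\lam_2$ and $m:=1/\lam$. Distinct ports have distance greater than $\lam$. Apply Proposition~\ref{P:cut} to $P$ with $\rho=\lam$ and $\eps=\delta$, and call the blocks \emph{pieces}.

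If the tile is taut, put $\lam:=\lam_1$ and $m:=1/\lam$, and apply Proposition~\ref{P:cut} in the same way to $P\setminus\{b\}$. Let $Y$ be the block containing $a$. Its link ends have distance at least $c_0\lam$ from $a$. Hence $[a,b]\subset Y$, and these link ends have distance at least $c_0\lam/2$ from $[a,b]$. Also $Y\cap P=\{a,b\}$, since $\lam<c$. Lemma~\ref{L:split} gives points $a=z_0,\dots,z_m=b$ with
\begin{equation}\label{E:nostretch}
 d(z_j,z_{j+1})>\lam/L .
\end{equation}
They cut $Y$ into trees $Z_0,\dots,Z_{m-1}$, where $z_j,z_{j+1}\in Z_j$. At most $M$ of these contain link ends. In this case the \emph{pieces} are the $Z_j$ and the blocks other than $Y$.

In both cases each piece has diameter at most $\lam$ and contains at most one point of $P$. Its ports are defined as in (a).

\smallskip
\emph{Step 2: Cubes for the pieces.} Divide $Q$ into \emph{cells} of side $\lam$, indexed by $(i_1,\dots,i_n)\in\{0,\dots,m-1\}^n$, and write $m=2m'+1$. We assign a cell to each piece.

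In the taut case, assign $Z_0,\dots,Z_{m-1}$ in order to a chain of exactly $m$ cells from $h(a)$ to $h(b)$, called the \emph{bar}. If these points lie on opposite facets, the bar is the straight row between them. Otherwise choose coordinates so that they lie on $\{x_1=0\}$ and $\{x_2=0\}$. The bar then has $i_3=\dots=i_n=m'$, and $(i_1,i_2)$ follows the path
\[
 (0,m')\to(k,m')\to(k,m'-k)\to(m',m'-k)\to(m',0).
\]
This chain has $m$ cells, and it turns at the cells of $Z_k$, $Z_{2k}$ and $Z_{m'+k}$. Among the $3M+1$ integers $k\in[m'-3M-2,\,m'-2]$, choose one for which none of these three pieces contains a link end. For either kind of bar, place each $z_j$ with $0<j<m$ at the center of the facet shared by the cells of $Z_{j-1}$ and $Z_j$.

Each $p\in P$ stays at $h(p)$. If the piece containing $p$ is not in the bar, give it the cell that has $h(p)$ as the center of a facet. In the maximum norm, a $\mu$-gate of $Q$ has distance at least $3^{-\mu}/2>2\lam$ from all other $\mu$-gates and from all other facets. So these cells are pairwise disjoint and satisfy (d). If they occur together with a bar, then the bar is straight and they lie on facets that it does not approach, so they miss it. The bar meets $\partial Q$ only in its two end cells, which also satisfy (d).

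The remaining pieces are \emph{loose}. Take any vertex of $Q$ as the origin, and consider the cells whose indices are all even and lie in $[2,m/3-1]$. We call them the \emph{depot} at that vertex. A depot has at least $(m/9)^n$ cells. They are pairwise disjoint and miss all cells that touch $\partial Q$. They also miss the bar, because each cell of the bar has an index within $3M+2$ of $m'$, and $m\ge243M$. By \eqref{E:lambda} and Proposition~\ref{P:cut}(c), any one depot has room for all loose pieces. We give the loose pieces distinct depot cells, subject to one rule. In the taut planar case, the arc $h([a,b])$ and the bar each divide $Q$ into two sides, which correspond through the two arcs of $\partial Q\setminus\{h(a),h(b)\}$. Each side of the bar contains a depot, and a loose piece $Z$ receives a cell on the side corresponding to the one that contains $h(Z)$.

\smallskip
\emph{Step 3: The topological problem.} A facet of an assigned cell is \emph{free} if it lies neither in $\partial Q$ nor in another assigned cell. We claim that the link ends of each piece $Z$ can be placed at distinct $\mu$-gates on free facets of its cell so that:
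\begin{itemize}
\item[(i)] the placement of the ports of $Z$ extends to an embedding $h_Z$ that maps the rest of $Z$ into the interior of the cell, and $h_Z$ and $h|_Z$ are like-oriented if $n=2$;
\item[(ii)] the wiring problem in $(0,1)^n$ that pairs the two ends of each link is solvable.
\end{itemize}
Note that every facet has at least $3^\mu\ge M$ gates available.

For $n\ge3$ any placement works. Indeed, (i) is clear. The complement in $(0,1)^n$ of the bar and the other, disjoint, cells is connected, and polygonal arcs do not disconnect it. So the pairs can be joined one after another.

Let $n=2$. Finite graphs in the plane are tame. So we can thicken each $h(Z)$ to a closed topological disk $D_Z\subset Q$ such that $h^{-1}(D_Z)=Z$ and $h^{-1}(\partial D_Z)$ is the set of ports of $Z$. We let $D_Z$ meet $\partial Q$ in a small arc around $h(p)$ if $Z$ contains $p\in P$, and not at all otherwise. The disks are taken disjoint, except that in the taut case the $D_{Z_j}$ are obtained by slicing a band around $h(Y)$ along cross-cuts through the points $h(z_j)$. If the bar turns at the cell of $Z_j$, we let the two cross-cuts that bound $D_{Z_j}$ share their endpoint on the inner side of the turn, as the corresponding facets do. This is possible because $Z_j$ has no link ends, so that $h(X)$ does not meet the edge of the band there.

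The disks now meet each other and $\partial Q$ in the same pattern as the cells. Map $\partial Q$ to itself, and each $\partial D_Z$ to the boundary of the cell of $Z$, by orientation preserving homeomorphisms that agree on overlaps, fix $h(P)$, and send each $h(z_j)$ to its assigned position. The images of the link ends of $Z$ lie on arcs or circles of $\partial D_Z$ shared neither with $\partial Q$ nor with another disk. Each corresponding part of the boundary of the cell contains a free facet, so we can arrange that these points go to $\mu$-gates on free facets. The regions of $Q$ complementary to the disks are disks with holes, and so are those complementary to the cells. By the rule in Step 2, their boundary curves correspond. By the Schoenflies theorem our maps extend to an orientation preserving homeomorphism $\Psi$ of $Q$. Then $h_Z:=\Psi\circ h|_Z$ satisfies (i). The arcs $\Psi(h([p,q]))$, where $p,q$ are the ends of a link, prove (ii).

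\smallskip
\emph{Step 4: Cubes for the links.} By (ii) and the choice of $\delta$, the positions of the ends $p,q$ of each link are joined by a chain of cubes of side $\delta$, as in Lemma~\ref{L:chain}. If the chain has $N$ cubes, then $N\le\delta^{-n}$, and so
\[
 d(p,q)>c_0\delta\ge N\delta/L .
\]
Lemma~\ref{L:split} cuts the link into $N$ consecutive parts. Each has diameter at most $\delta$ and exactly two ports, at distance greater than $\delta/L$. Embed these parts in order into the cubes of the chain, with the ports at the centers of the entry and exit facets and all else in the interior. As there are only two ports, for $n=2$ we can keep the cyclic orders given by $h$. We obtain axial tiles whose cubes miss $\partial Q$.

The children are these tiles and the pieces. A piece that is a block is a plain tile, by Proposition~\ref{P:cut}(b). Each $Z_j$ is an axial tile, by \eqref{E:nostretch}, the distance bounds in Step 1, and the choice of the turns. Distinct ports have received distinct positions, and all other points go to the interiors of their cubes, so $h'$ is an embedding. All positions of ports lie in $(\delta/2)\Z^n$, since $\delta\le3^{-\mu}\lam$. The other assertions hold by construction.
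\end{proof}

\subsection{The Bi-Lipschitz Embedding}\label{s:embed}

\begin{prop}\label{P:embed}
There is a constant $\Lambda$, depending only on the data, with the following property. For every tile $(X,Q,h)$ there is a $\Lambda$-bi-Lipschitz embedding $f\colon X\to Q$ such that
\begin{equation}\label{E:boundary}
 f=h\ \text{ on }P,\qquad \dist(x,P)\le\delta^{-2}\dist(f(x),\partial Q)\ \text{ for all }x\in X .
\end{equation}
If $n=2$, then $f$ and $h$ are like-oriented.
\end{prop}
\begin{proof}
Iterate Proposition~\ref{P:subdiv}. By (b) and (c), the tiles of generation $k$ together define an embedding of $X$, and these embeddings converge uniformly to a map $f$. For every tile in the construction, $f$ maps the tree into the cube and agrees with the embedding of that tile at the ports. The last assertion will follow from \S\ref{s:basic} once $f$ is known to be injective.

\smallskip
\emph{The boundary estimate.} Choose tiles $X=X^0\supset X^1\supset\cdots$ containing $x$, each a child of the previous one, with cubes $Q^k$ of side $r_k$. We claim that
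\[
 Q^k\cap\partial Q\ne\emptyset\quad\Longrightarrow\quad\dist(x,P)\le r_k/\delta .
\]
This is clear for $k=0$. Let $k\ge1$. By (d), a point of $Q^k\cap\partial Q$ lies in the relative interior of a facet of $Q^{k-1}$ that contains the image of a port $p$ of $X^{k-1}$. That whole facet then lies in $\partial Q$, so $p\in P$ by repeated use of (c). Hence $\dist(x,P)\le r_{k-1}\le r_k/\delta$, as claimed.

If all the $Q^k$ meet $\partial Q$, then $x\in P$. Otherwise let $Q^k$ be the last one that does. Since $Q^{k+1}$ is triadic, $\dist(f(x),\partial Q)\ge r_{k+1}\ge\delta r_k$. This proves \eqref{E:boundary}. The same estimate holds in every tile of the construction.

\smallskip
\emph{The upper bound.} Put $\Lambda_0:=\sqrt n\,L/\delta$. First let $p$ be a port of some tile and let $x\ne p$ lie in that tile. Follow the descendants that contain $p$, and let $r$ be the side of the last one that also contains $x$. The arc $[p,x]$ leaves the next one through a port other than $p$. So $d(p,x)\ge\delta r/L$, and
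\begin{equation}\label{E:port}
 |f(x)-f(p)|\le\sqrt n\,r\le\Lambda_0\,d(x,p).
\end{equation}

Now let $x\ne y$ be arbitrary. Take a tile of the latest generation containing both, and let $r$ be its side. Let $X_1\ni x$ and $X_2\ni y$ be children of it. The arc $[x,y]$ leaves $X_1$ at a port $p$ and enters $X_2$ at a port $q$. If $p=q$, apply \eqref{E:port} twice. If $p\ne q$, then $[p,q]$ contains two ports of one child, so $d(x,y)\ge\delta r/L$. In either case
\[
 |f(x)-f(y)|\le2\Lambda_0\,d(x,y).
\]

\emph{The lower bound.} Keep $x,y,r,X_1,X_2$, and put $t:=|f(x)-f(y)|$. The cubes $Q_1,Q_2$ of the two children have disjoint interiors. So $f(x)$ is within $t$ of $\partial Q_1$, and $f(y)$ is within $t$ of $\partial Q_2$. By the boundary estimate there are ports $p'$ of $X_1$ and $q'$ of $X_2$ with $d(x,p')\le\delta^{-2}t$ and $d(y,q')\le\delta^{-2}t$. If $p'=q'$, then $d(x,y)\le2\delta^{-2}t$. Otherwise (c) and \eqref{E:port} give
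\[
 \tfrac12\delta\,d(x,y)\le\tfrac12\delta r\le|f(p')-f(q')|\le(1+2\Lambda_0\delta^{-2})\,t. \qedhere
\]
\end{proof}

\begin{cor}\label{C:tree}
Let $X$ be any $1$-bounded turning, $(H,s)$-homogeneous tree, and let $Q$ be a triadic cube of side $r\ge\diam X$. Let $P$ be a non-empty $cr$-separated set of leaves. Suppose $h$ embeds the hull of $P$ into $Q$, taking $P$ to $\mu$-gates and all other points to the interior. Then there is a $\Lambda$-bi-Lipschitz embedding $f\colon X\to Q$ that satisfies \eqref{E:boundary}.

If $n=2$, $P$ is a single leaf, and $g\colon X\to\R^2$ is a topological embedding, then $f$ can be chosen so that $f$ and $g$ are like-oriented.
\end{cor}
\begin{proof}
Take an increasing sequence of finite subtrees that contain $P$ and have dense union. Extend $h$ to each of them by drawing the additional branches inside $Q$. If $n=2$ and there is only one port, these can be drawn with the cyclic orders given by $g$. This produces plain tiles. Apply Proposition~\ref{P:embed} and pass to a limit as in \S\ref{s:basic}.
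\end{proof}

\section{Proof of the Main Theorem}\label{S:proof}

We show in \S\ref{s:nec} that the dimension bound in (A) and (B) is necessary, and in \S\ref{s:A} and \S\ref{s:B} that it is sufficient. Part (C) is proved in \S\ref{s:C}.

\subsection{Necessity}\label{s:nec}
Let $X$ be as in (A) or (B), and let $\varphi\colon X\to\R^n$ be a bi-Lipschitz embedding. In case (A), $X$ is locally connected, so points can be joined by arcs of diameter at most a fixed multiple of their distance.

Suppose $\varphi(X)$ is not porous. Then for every $\eps>0$ there is a ball, say of radius $R$, all of whose points are within $\eps R$ of $\varphi(X)$. When $X$ is bounded we may also require $R<\eps$, by starting from a smaller $\eps$ and shrinking the ball. On a great circle of this ball take finitely many points $w_j$ with consecutive distances at most $\eps R$, including an antipodal pair $w_\pm$. Choose $x_j\in X$ with $|\varphi(x_j)-w_j|\le\eps R$. Join consecutive $x_j$ by arcs of diameter $O(\eps R)$. In case (A) these lie in $X$, and in case (B) they lie in a tree containing all the $x_j$.

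The two semicircles thus give two paths from $x_-$ to $x_+$. For small $\eps$ their union contains no Jordan curve, so both contain the same arc from $x_-$ to $x_+$. Choose $z$ on this arc with $d(z,x_-)=d(z,x_+)$. This distance is at least a fixed multiple of $R$. But $z$ is within $O(\eps R)$ of points $x_i,x_j$ with $w_i,w_j$ on opposite semicircles. Then $|w_i-w_j|=O(\eps R)$, so $w_i$ is within $O(\eps R)$ of $w_-$ or $w_+$. Hence $z$ is within $O(\eps R)$ of $x_-$ or $x_+$, a contradiction for small $\eps$. Therefore $\varphi(X)$ is porous and $\dimA(X)<n$. \qed

\subsection{Proof of (A)}\label{s:A}
Fix $s$ with $\dimA(X)<s<n$. If $X$ is a tree, pass to the diameter distance and apply Corollary~\ref{C:tree} with $P$ a single leaf, $c=c_0/2$, and $\mu$ as small as allowed. This gives the quantitative statement for trees.

Now let $X$ contain Jordan curves. We recall its structure; compare \cite[\S51, VII]{Ku}. All the Jordan curves lie in a finite connected graph $G\subset X$. Indeed, we can add them one at a time, along with connecting arcs, and each adds only finitely many arcs because every new arc with both ends on the graph closes a new Jordan curve. Each of the countably many components of $X\setminus G$ is attached to $G$ at a single point, since otherwise there would be a further Jordan curve. A subtree of $G$, together with the components attached to it, is a tree. This tree is of bounded turning: for nearby points its arc coincides with any small arc of $X$ between them, since $X$ has no small Jordan curves. Below we cut $G$ only at interior points of edges to which nothing is attached.

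Subdivide $G$ so that it is simplicial, and cut out disjoint closed stars around its vertices. Embed the stars in disjoint triadic cubes, with their cut points at gates and all else in the interiors. We do this so that the wiring problem in $\R^n$ given by the middle parts of the edges is solvable. For $n\ge3$ this is automatic. For $n=2$, embed $G$ in the plane, thicken the stars to disjoint disks, and move these onto squares by a homeomorphism of the plane, as in Step 3 above. Lemma~\ref{L:chain} gives a chain for each edge. Cut the middle part of the edge into one arc for each cube of its chain, and embed that arc in that cube, from the center of the entry facet to the center of the exit facet.

In this way $X$ is cut into finitely many bounded turning trees $X_i$, with cubes $Q_i$ that have disjoint interiors. The cut points in $X_i$ form a set $P_i$ of leaves of $X_i$, and distinct cut points have distinct positions. Give $X_i$ a small multiple of its diameter distance, and apply Corollary~\ref{C:tree} with $H,\mu$ large and $c$ small. The resulting maps agree at the cut points. They define $f\colon X\to\R^n$, which is bi-Lipschitz on each $X_i$ and satisfies
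\[
 f(X_i)\subset Q_i,\qquad \dist(x,P_i)\le C\dist(f(x),\partial Q_i)\quad\text{for }x\in X_i,
\]
with some constant $C$.

Any $x,y\in X$ lie in a connected set of diameter $O(d(x,y))$, and it is covered by the finitely many closed sets $X_i$. So $f$ is Lipschitz. Let $x\in X_i$ and $y\in X_j$ with $i\ne j$, and put $t:=|f(x)-f(y)|$. There are $p\in P_i$ and $q\in P_j$ within $Ct$ of $x$ and $y$ respectively. If $p=q$, then $d(x,y)\le2Ct$. Otherwise $0<|f(p)-f(q)|=O(t)$. As there are finitely many cut points, this bounds $t$ below by a positive constant, while $d(x,y)\le\diam X$. So $f$ is bi-Lipschitz. \qed

\smallskip
For a Jordan curve the argument can be made quantitative. We may assume the curve is $1$-bounded turning with diameter one. Cut it at two points of distance one, and at a point equidistant from them on each of the two arcs between them. The four resulting arcs are $1$-bounded turning, and each has ends at distance at least $1/2$. Use four unit cubes around a common $(n-2)$-face, with the cut points at the centers of the shared facets.

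\subsection{Proof of (B)}\label{s:B}
Fix $s$ with $\max\{1,\dimA(X)\}<s<n$. By \S\ref{s:basic} it suffices to embed the finite subsets of $X$ with a uniform constant. The hull of such a subset need not be homogeneous with a uniform constant, so we replace it by a better tree. After passing to the diameter distance, (B) follows from Corollary~\ref{C:tree} and the next result. Its two steps are versions, for bounded turning trees and with no loss in the exponent, of Gupta's removal of Steiner points \cite{Gu} and of the completion of doubling tree metrics by Gupta and Talwar \cite{GT}.

\begin{prop}\label{P:complete}
Let $s>1$, and let $E$ be a finite $(H,s)$-homogeneous subset, with at least two points, of a $1$-bounded turning tree. Then $E$ lies in a finite, $1$-bounded turning, $(H',s)$-homogeneous tree $(T',d')$ with $d\le d'\le A'd$ on $E$. Here $H'$ and $A'$ depend only on $H$ and $s$.
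\end{prop}
\begin{proof}
All constants in this proof depend only on $H$ and $s$.

\smallskip
\emph{Step 1: A combinatorial tree on $E$.} View the hull of $E$ as a graph whose vertices are its branch points and the points of $E$. We give each vertex $z$ a label $e(z)\in E$, starting with $e(z)=z$ on $E$. To \emph{fill} a ball centered in $E$ means to copy labels along edges, from labeled to unlabeled vertices of the ball, until all its vertices are labeled. This is possible by \eqref{E:mono}.

Let $k$ increase through the integers, starting with $2^k$ less than all distances between vertices. At stage $k$ take a maximal $2^k$-separated subset of $E$. By greedy coloring, split it into a bounded number $C_1$ of classes that are $(5\cdot2^k)$-separated. For each class in turn, fill the disjoint balls of radius $2^{k+1}$ about its points. Each class raises $\max d(z,e(z))$ by at most $2^{k+2}$. After stage $k$ all vertices within $2^k$ of $E$ are labeled. Hence
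\[
 d(z,e(z))\le16\,C_1\dist(z,E).
\]
The vertices with a given label span a connected subgraph. Contracting these subgraphs gives a combinatorial tree $G$ with vertex set $E$. The vertices of the $G$-path from $x$ to $y$ are labels of vertices on $[x,y]$. So they form a set of diameter at most $A\,d(x,y)$, where $A:=1+32\,C_1$.

The \emph{length} of an edge of $G$ is the distance between its ends. Root $G$. The path between the far ends of two edges contains one of these edges. So the far ends of the edges of length at least $\ell$ are $(\ell/A)$-separated. Thus, for $\ell\le R$,
\begin{equation}\label{E:edges}
 \text{a set of diameter $\le R$ contains at most $H(AR/\ell)^s$ edges of length $\ge\ell$.}
\end{equation}

\emph{Step 2: Replacing edges by segments.} Embed $E$ isometrically in a normed space. List the edges $e_1,e_2,\dots$ so that their lengths satisfy $\ell_1\le\ell_2\le\cdots$. Starting from the discrete set $E$, we attach an abstract segment $S_i$, with midpoint $m_i$, for each $e_i$ in turn. We map $S_i$ affinely to the normed space. For two points in one component of the resulting forest, $d'$ is the diameter of the image of the arc between them.

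Let $x$ be an end of $e_i$. An index $j<i$ is a \emph{candidate} for this end if $m_j$ lies in the current component of $x$, and
\[
 \ell_j\le\ell_i/100,\qquad d'(x,m_j)\le10\,\ell_j .
\]
Put $x':=m_j$ for the largest candidate $j$, and $x':=x$ if there is none. If $e_i$ has ends $x,y$, attach $S_i$ at $x'$ and $y'$. It joins the components of $x$ and $y$, which were different. Since $d'(x,x')$ and $d'(y,y')$ are at most $\ell_i/10$, the length of $S_i$ lies in $[0.8\,\ell_i,1.2\,\ell_i]$. All points of $S_i$ are within $1.3\,\ell_i$ of both $x$ and $y$, and $d'(x,y)\le1.4\,\ell_i$.

In the end we have a finite $1$-bounded turning tree $(T',d')$. For $x,y\in E$, the arc $[x,y]$ of $T'$ is covered by the arcs between consecutive vertices of the $G$-path. Hence $d\le d'\le4A\,d$ on $E$.

\smallskip
\emph{Claim: A ball $B\subset T'$ of radius $t$ meets boundedly many $S_i$ with $\ell_i\ge t$.} By \eqref{E:edges}, for each $\ell\ge t$ it meets boundedly many with $\ell_i\in[\ell,100\ell]$. Call $S_i$ \emph{long} if $\ell_i\ge100t$, and assume that $B$ meets at least two long segments. A segment touches others only at its ends and its midpoint. As $B$ is connected, it contains an end or the midpoint of each long segment that it meets.

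If $B$ contains the midpoint of a long $S_j$, put $\tau:=\ell_j$. All segments attached at $m_j$ are longer still, so $B$ meets only these and $S_j$. If $B$ contains no such midpoint, put $\tau:=100t$. In either case, every long $S_k$ that meets $B$, apart from $S_j$ in the first case, has $\ell_k\ge\tau$ and has an end $x'\in B$ such that all candidates for the corresponding end $x$ of $e_k$ have length at most $\tau$. In particular, $d'(x,x')\le10\tau$.

Suppose that $S_i$ also meets $B$ and that $2\tau\le\ell_i\le\ell_k/100$. Then
\[
 d'(x,m_i)\le10\tau+2t+0.6\,\ell_i\le10\,\ell_i\le\ell_k/10 .
\]
The arc $[x,m_i]$ is a union of half-segments, and it is too small to contain half of any $S_l$ with $l\ge k$. So it was present before $S_k$ was attached. Thus $i$ was a candidate of length greater than $\tau$, a contradiction. Hence the lengths in question lie in $[t,100t]\cup[\tau,2\tau]\cup[\ell^*/100,\ell^*]$, where $\ell^*$ is the largest of them. The claim follows.

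\smallskip
Finally, let $F\subset T'$ be $t$-separated with diameter at most $R$, where $R\ge t$. Since $E$ is homogeneous, $O((R/t)^s)$ points of $F$ are within $t/3$ of $E$. The others lie on segments with $\ell_i>t/4$. By the claim, the segments with $\ell_i\ge R$ carry $O(R/t)$ points of $F$. By \eqref{E:edges}, the remaining segments with $2^jt\le\ell_i<2^{j+1}t$, where $j\ge-2$, carry $O\big(2^j(R/(2^jt))^s\big)$ points. Since $s>1$, the total is $O((R/t)^s)$.
\end{proof}

\subsection{Planar Trees}\label{s:C}
Bonk and Meyer \cite{BM} proved that every quasiconformal tree is quasisymmetrically equivalent to a geodesic tree, that is, one in which each arc $[x,y]$ has length $d(x,y)$. They also made the Hausdorff dimension close to one. We need the same for the Assouad dimension. The proof below follows their idea of giving small weight to everything away from the main arcs at each scale; see also \cite{Ki}.

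\begin{lma}\label{L:weight}
Let $(T,d)$ be a doubling geodesic tree and let $\alpha>1$. Then there is a geodesic metric $d'$ on $T$ such that the identity $(T,d)\to(T,d')$ is quasisymmetric and $\dimA(T,d')\le\alpha$.
\end{lma}
\begin{proof}
Let $T$ be $(H,s)$-homogeneous with diameter one. Balls refer to $d$. We choose $\lam,\eps\in(0,1/4)$ below. Let $N_0\subset N_1\subset\cdots$ be maximal $\lam^k$-separated sets, with hulls $T_k$. Put
\[
 \theta_k:=\min\{1,\lam^{-k-1}\dist(\cdot,T_k)\},\qquad
 w_k:=\eps^{\theta_0+\dots+\theta_{k-1}},\qquad \omega_k:=\lam^kw_k .
\]
The $w_k$ decrease to a function $w$, and $w=w_k$ on $T_k$. Let $d'(x,y)$ be the integral of $w$ over $[x,y]$ with respect to length.

The exponent defining $w_k$ is $2\lam^{-k}$-Lipschitz. So the values of $w_k$ on any set of diameter $O(\lam^k)$ are comparable. Also, $[x,y]$ lies in $T_{k+1}$ except for two end pieces of length at most $\lam^{k+1}$. Therefore
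\begin{equation}\label{E:dprime}
 d'(x,y)\simeq\omega_k(x)\qquad\text{when }4\lam^{k+1}<d(x,y)\le4\lam^k,
\end{equation}
with constants depending on $\lam$ and $\eps$. Since $\eps\lam\le\omega_{k+1}/\omega_k\le\lam$, it follows that $d'$ is a metric and that the identity is quasisymmetric. Being additive along arcs, $d'$ is geodesic.

For $v\in N_k$, call $B=B(v,2\lam^k)$ a ball of level $k$ and put $\beta(B):=\max_B\omega_k$. Its $d'$-diameter is at most $4\beta(B)$. Give each ball of level $k+1$ a parent of level $k$ whose center is within $\lam^k$ of its own. Then $B$ has at most $H(2/\lam)^s$ children $B'$. They satisfy $B'\subset B$ and $\beta(B)\lesssim\beta(B')\le\lam\beta(B)$.

The set $T_k\cap B$ is covered by $2K$ arcs of length at most $2\lam^k$. Indeed, $T_k$ is the union of the arcs $[v,y]$ with $y\in N_k$. At most $K$ of these have length less than $3\lam^k$, and Lemma~\ref{L:rays} with $t=\lam^k$ handles the rest. Hence at most $C/\lam$ children have their center within $3\lam^{k+1}$ of $T_k$, where $C=C(H,s)$. On every other child $\theta_k=1$, and so $\beta(B')\le\eps\lam\beta(B)$. Choosing first $\lam$ and then $\eps$ small, we get
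\begin{equation}\label{E:sum}
 \sum_{B'}\beta(B')^\alpha\le\big(C\lam^{\alpha-1}+H(2/\lam)^s\eps^\alpha\big)\beta(B)^\alpha\le\beta(B)^\alpha .
\end{equation}

Let $F\subset T$ have at least two points and $d'$-diameter at most $R$, and let $0<t\le R$. Fix $x\in F$ and take the largest $k$ with $F\subset B(x,4\lam^k)$. Boundedly many balls of level $k$ meet $F$, and by \eqref{E:dprime} they have $\beta\lesssim R$. By K\H{o}nig's lemma, each point of $F$ lies in every member of an infinite line of descendants of one of them. Stop each line at its first ball with $\beta\le t$. The stopped balls cover $F$ and have $d'$-diameter at most $4t$. Those of level greater than $k$ have $\beta\gtrsim t$. So by \eqref{E:sum} there are $O((R/t)^\alpha)$ stopped balls, and $\dimA(T,d')\le\alpha$.
\end{proof}

\begin{proof}[Proof of \textup{(C)}]
We may assume $\alpha<2$. By the theorem of Bonk and Meyer and Lemma~\ref{L:weight}, the tree is quasisymmetrically equivalent to a geodesic tree of Assouad dimension at most $\alpha$. Corollary~\ref{C:tree} gives a bi-Lipschitz embedding of the latter into $\R^2$. A bi-Lipschitz image of a geodesic space is quasiconvex and has the same Assouad dimension.
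\end{proof}

The complement of the resulting tree in the sphere is a John domain, as it is for every bounded turning planar tree \cite[Theorem~4.5]{NV}. If the given tree already lies in the plane, we can say more by using the following result.

\begin{thm}[{Ioannidis and Vellis \cite[Theorem~1.7]{IV}}]\label{T:IV}
Let $T\subset\R^2$ be a quasiconformal tree. A quasisymmetric embedding $T\to\R^2$ that preserves the cyclic order of the branches at every branch point extends to a quasiconformal homeomorphism of $\R^2$.
\end{thm}

\begin{cor}\label{C:global}
For every quasiconformal tree $T\subset\R^2$ and every $\alpha>1$, some quasiconformal homeomorphism of $\R^2$ maps $T$ onto a quasiconvex tree of Assouad dimension at most $\alpha$.
\end{cor}
\begin{proof}
By the last part of Corollary~\ref{C:tree}, the embedding in the proof of (C) can be chosen like-oriented with the inclusion of $T$. Apply Theorem~\ref{T:IV}.
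\end{proof}

For trees with uniformly separated branch points, and with Hausdorff dimension in place of Assouad dimension, this is contained in \cite[Theorem~1.5]{IV}. There, in addition, every point of the image other than a leaf is interior to a line segment in the image. We do not obtain that property.

Neither hypothesis in (A) can simply be omitted. The Laakso type space in \cite[Theorem~2.3]{LP} is geodesic, doubling and topologically planar, but it has infinitely many loops and has no bi-Lipschitz embedding into any $\R^n$. Without bounded turning, there is even a doubling arc with no such embedding \cite[Section~1]{DEV}.

\end{document}
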